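\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[The Katok--Spatzier conjecture for actions with bounded walls]{The Katok--Spatzier conjecture for totally Anosov actions with bounded walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\begin{abstract}
We consider smooth, cone transitive, totally Anosov actions of $\R^k$ in which each Lyapunov hyperplane acts with bounded derivative on its own coarse Lyapunov distributions. We prove that such an action is either smoothly conjugate to an algebraic action, or factors smoothly onto an Anosov flow on a closed orbifold. Nothing is assumed about the manifold, invariant measures, accessibility, or the dimensions of the coarse Lyapunov distributions.

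We also show that the boundedness hypothesis can be read off from periodic orbits. It holds when the derivatives at periodic points are uniformly diagonalizable, and when the coarse Lyapunov distributions split into uniformly quasiconformal subbundles. The case of one dimensional distributions recovers, with a new proof, the smooth case of the main theorem of Spatzier and Vinhage on totally Cartan actions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\alpha\colon\R^k\curvearrowright M$ be a locally free $C^\infty$ action on a closed connected manifold, with $k\geq2$ and orbit foliation $\cO$. An element $a\in\R^k$ is \emph{Anosov} if $\alpha(a)$ is normally hyperbolic to $\cO$, and $\alpha$ is \emph{totally Anosov} if such elements are dense. The action is \emph{cone transitive} if some point has a dense orbit under an open cone whose closure consists of $0$ and Anosov elements. A point is \emph{periodic} if its orbit is compact.

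A totally Anosov action has a continuous invariant splitting
\begin{equation*}
TM=T\cO\oplus\bigoplus_{\chi\in\Delta}E^\chi
\end{equation*}
into \emph{coarse Lyapunov distributions}. Here $\Delta$ is a finite set of nonzero linear functionals, no two positively proportional, and $a$ contracts $E^\chi$ uniformly exactly when $\chi(a)<0$. We call the Lyapunov hyperplanes $\ker\chi$ the \emph{walls} of $\alpha$.

An action is \emph{algebraic} if it has the form $\Gamma gK\mapsto\Gamma g\rho(a)K$ on $\Gamma\backslash G/K$. Here $G$ is a Lie group, $K$ is a compact subgroup, $\Gamma$ is a cocompact lattice and $\rho$ is a homomorphism from $\R^k$ to the centralizer of $K$. A \emph{rank one factor} is a flow $\psi$ on a space $Y$, together with a surjection $\pi\colon M\to Y$ and a nonzero linear functional $\sigma$ such that $\pi\circ\alpha(a)=\psi^{\sigma(a)}\circ\pi$.

Katok and Spatzier conjectured that a higher rank Anosov action with no rank one factor is algebraic. Vinhage \cite{Vinhage} disproved this using time changes of products of Anosov flows, and Maldonado and Son \cite{MS} extended his construction. These counterexamples are not totally Anosov. Indeed, Theorem 4 of \cite{MS} shows that a totally Anosov time change of a product of three dimensional flows is again a product, up to automorphism. This supports the revised conjecture, in which the action is assumed to be totally Anosov \cite{SV}.

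On nilmanifolds, the conjecture for $\Z^k$ actions is a theorem of Rodriguez Hertz and Wang \cite{RHW}. On arbitrary manifolds, Spatzier and Vinhage \cite{SV}, following Kalinin and Spatzier \cite{KaSp}, proved the revised conjecture for cone transitive \emph{totally Cartan} actions, those with $\dim E^\chi=1$ for all $\chi$. For distributions of higher dimension there are classification theorems of Kalinin and Sadovskaya \cite{KaSa06,KaSa07}, of Damjanovi\'c and Xu \cite{DX}, and of Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX}. They use hypotheses such as ergodicity or transitivity of the walls, accessibility, or the absence of opposite exponents. These exclude Anosov rank one factors in advance, and they come together with conformality, integrability or nonresonance conditions. What has been missing beyond the Cartan case is a way to produce a smooth rank one factor when the action is not algebraic.

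\subsection{Main results}

In any totally Anosov action, the derivative of $\ker\chi$ on $E^\chi$ grows subexponentially. We study the case in which it does not grow.

\begin{definition}
A totally Anosov action has \emph{bounded walls} if, for every $\chi\in\Delta$,
\begin{equation*}
\sup\big\{\|D_x\alpha(h)|_{E^\chi}\| : h\in\ker\chi,\ x\in M\big\}<\infty.
\end{equation*}
\end{definition}

This is a nonlinear form of the absence of Jordan blocks. It holds for every algebraic Anosov action with $\operatorname{Ad}\rho(\R^k)$ diagonalizable over $\mathbb C$. It places no restriction on the dynamics transverse to the wall. For instance, it holds for every product of Anosov flows, whatever their dimensions and spectra.

\begin{mainthm}\label{thm:main}
Let $\alpha\colon\R^k\curvearrowright M$ be a $C^\infty$, cone transitive, totally Anosov action with bounded walls. Then at least one of the following holds:
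\begin{enumerate}
\item $\alpha$ is $C^\infty$ conjugate to an algebraic action;
\item $\alpha$ has a rank one factor $\pi\colon M\to Y$ in which $Y$ is a closed orbifold, $\pi$ is a $C^\infty$ submersion, and the flow on $Y$ is a $C^\infty$ Anosov flow.
\end{enumerate}
\end{mainthm}

A map to an orbifold is called a submersion if it lifts locally to submersions into the orbifold charts.

Theorem \ref{thm:main} is the combination of two results. For a wall $H$, let $Y_H$ be the space obtained by identifying the points of $M$ that no continuous $H$-invariant function separates. It carries a flow of $\R^k/H$, and it is the largest topological factor on which $H$ acts trivially. The first result says that this factor is always smooth.

\begin{mainthm}\label{thm:factor}
Let $\alpha$ be as in Theorem \ref{thm:main} and let $H$ be a wall. Then $Y_H$ is a closed orbifold, $M\to Y_H$ is a $C^\infty$ submersion, and the induced flow is $C^\infty$. Either $Y_H$ is a point, or the flow is a transitive flow on a circle, or the flow is Anosov.
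\end{mainthm}

\begin{mainthm}\label{thm:algebraic}
Let $\alpha$ be as in Theorem \ref{thm:main}. If $Y_H$ is a point or a circle for every wall $H$, then $\alpha$ is $C^\infty$ conjugate to an algebraic action.
\end{mainthm}

Theorem \ref{thm:main} falls short of the full revised conjecture in two respects. First, we do not treat unbounded walls, which occur for algebraic actions with Jordan blocks. Second, we allow orbifold factors, a convention also mentioned in \cite{SV}. If the orbifold is finitely covered by a manifold, then a finite cover of $\alpha$ has a manifold factor. We do not know whether this is always so.

\subsection{Applications}

Boundedness of the walls is determined by periodic data.

\begin{mainthm}\label{thm:periodic}
For a $C^\infty$, cone transitive, totally Anosov action $\alpha$, the following are equivalent:
\begin{enumerate}
\item $\alpha$ has bounded walls;
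\item for every $\varepsilon>0$ there is $T$ such that $\|D_p\alpha(c)|_{E^\chi}\|<\varepsilon$ whenever $\chi\in\Delta$, $p$ is periodic, $\alpha(c)p=p$ and $\chi(c)<-T$.
\end{enumerate}
\end{mainthm}

Condition (2) always holds with the spectral radius in place of the norm. So the only way to have an unbounded wall is for derivatives at periodic points to be, asymptotically, far from normal.

An invariant subbundle $F$ is \emph{uniformly quasiconformal} if the product $\|D_x\alpha(a)|_F\|\cdot\|(D_x\alpha(a)|_F)^{-1}\|$ is bounded over all $a$ and $x$.

\begin{maincor}\label{cor:conformal}
Let $\alpha$ be a $C^\infty$, cone transitive, totally Anosov action. The conclusion of Theorem \ref{thm:main} holds in each of the following cases:
\begin{enumerate}
\item the maps $D_p\alpha(c)$, for $p$ periodic and $\alpha(c)p=p$, can be diagonalized over $\mathbb C$ by matrices of uniformly bounded condition number;
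\item each $E^\chi$ is a direct sum of continuous, invariant, uniformly quasiconformal subbundles.
\end{enumerate}
If the subbundles in (2) are line bundles, the conclusion holds for a finite cover of $\alpha$ with $Y$ a manifold.
\end{maincor}

For totally Cartan actions, the last statement gives the $C^\infty$ case of the main theorem of \cite{SV}. Our proof does not use that theorem. Finally, suspension gives a result for $\Z^k$ actions.

\begin{maincor}\label{cor:Zk}
Let $\Z^k$ act by $C^\infty$ diffeomorphisms of a closed connected manifold $N$, and suppose that the suspension satisfies the hypotheses of Theorem \ref{thm:main}. Then either the action is $C^\infty$ conjugate to an affine action on an infranilmanifold, or there is an equivariant $C^\infty$ submersion from $N$ onto a closed orbifold of positive dimension on which $\Z^k$ acts by powers of one Anosov diffeomorphism.
\end{maincor}

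\subsection{Structure of paper}

Section \ref{sec:prelim} collects facts about coarse Lyapunov foliations. It includes an interpolation estimate which takes the place of normal forms and needs no condition on the spectrum.

In Section \ref{sec:wall} we fix a wall and take all limits of its elements along center leaves. Such limits were introduced, on coarse Lyapunov leaves, by Katok and Spatzier \cite{KS97}. We show by a Baire category argument that they form a compact groupoid containing all stable and unstable holonomies.

Theorem \ref{thm:factor} is proved in Section \ref{sec:factor}. The groupoid gives a Lie group acting on each center leaf and a bundle of Lie algebras over $M$, as in Molino's theory of Riemannian foliations \cite{Molino}. The main point is Lemma \ref{lem:rank}, which uses hyperbolicity to rule out singular orbits. Smoothness of the factor then follows from Journ\'e's lemma, as in the work of Damjanovi\'c and Zhang \cite{DZ} on the persistence of a given factor.

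Theorem \ref{thm:algebraic} is proved in Section \ref{sec:algebraic}. We show that the Lyapunov exponents are constant and that the Lyapunov splitting is smooth. Resonant components are smooth because their graphs are homogeneous, a principle used by Wilkinson \cite{Wilkinson} for the cohomological equation. We then build an Ambrose--Singer connection \cite{AS}. Invariant connections play a similar role in \cite{BL} and, for lattice actions, in \cite{LM}.

Section \ref{sec:applications} contains the proofs of Theorem \ref{thm:periodic} and the corollaries. The use of a closing argument to control the derivative along a wall goes back to \cite{KaSp}.

\section{Coarse Lyapunov foliations}\label{sec:prelim}

Throughout the paper $A=\R^k$, and we write $ax$ for $\alpha(a)x$ and $Da$ for $D\alpha(a)$. The action is $C^\infty$ and totally Anosov. The only consequence of cone transitivity that we use is that periodic points are dense \cite[Lemma 4.17]{SV}. This property passes to finite covers.

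\subsection{Foliations and regularity}

For Anosov elements $a_1,\dots,a_n$, the bundle $\bigcap_iE^s_{a_i}$ is tangent to a continuous invariant foliation with uniformly $C^\infty$ leaves, called a \emph{common stable foliation}. The coarse Lyapunov distributions are the minimal nonzero bundles of this form, and $TM$ is their direct sum with $T\cO$ \cite[Lemma 4.5 and Corollary 4.6]{SV}.

The elements that uniformly contract a given coarse Lyapunov distribution form an open convex cone. This cone and its negative are disjoint and have dense union, so the cone is a half space $\{\chi<0\}$. This gives the indexing by $\Delta$ used in the introduction. We scale the functionals so that negatively proportional elements of $\Delta$ are opposite, and we put $E^{-\chi}=0$ if $-\chi\notin\Delta$. The foliation tangent to $E^\chi$ is $W^\chi$.

For any $b\in A$, the bundle $E^s_b=\bigoplus_{\chi(b)<0}E^\chi$ is the intersection of the stable bundles of the Anosov elements near $b$. It is therefore tangent to a common stable foliation $W^s_b$. We put $E^u_b=E^s_{-b}$ and $W^u_b=W^s_{-b}$. Saturating a common stable foliation by orbits gives the corresponding \emph{weak} foliation.

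\begin{lemma}\label{lem:minimal}
Every weak stable leaf of an Anosov element $a$ is dense.
\end{lemma}

\begin{proof}
Let $Z$ be the closure of such a leaf. If $p$ is periodic and close to $Z$, then the local unstable leaf of $p$ meets $Z$. The backward iterates of an intersection point accumulate on the orbit of $p$, so $p\in Z$. Since periodic points are dense, $Z$ is open. Hence $Z=M$.
\end{proof}

A continuous function is \emph{smooth along} a foliation if its restrictions to the leaves are $C^\infty$ and its leafwise derivatives of each order are bounded. Journ\'e's lemma \cite{Journe} concerns two transverse continuous foliations of complementary dimensions with uniformly $C^\infty$ leaves. It says that a function which is smooth along both is $C^\infty$, with bounds that depend only on the bounds in the hypotheses. We use two consequences.

First, if a foliation with uniformly $C^1$ leaves is subfoliated by two such foliations, then its leaves are uniformly $C^\infty$ \cite[Lemma 4.1]{KaSa06}.

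Second, a function on $M$ that is smooth along $\cO$ and along every $W^\chi$ is $C^\infty$. Indeed, if a common stable foliation contains two different $W^\chi$, then an Anosov element separating them splits it into two smaller common stable foliations. By induction the function is smooth along the stable and unstable foliations of an Anosov element. It is then smooth along the weak stable foliation, and finally on $M$.

\subsection{Higher derivatives}

A continuous vector bundle $\cV\to M$ is \emph{smooth along} a foliation $W$ if its transition functions are. An \emph{action} on such a bundle is a continuous lift of $\alpha$ to linear bundle maps $B_a$ which are smooth along $W$, locally uniformly in $a$. We use the same terms for affine bundles.

\begin{lemma}\label{lem:higher}
Let $W$ be a common stable foliation, and let $S\subset A$ satisfy $\sup_{c\in S}\|Dc|_{TW}\|<\infty$.
\begin{enumerate}
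\item The derivatives of each order of $c$ along $W$ are bounded uniformly in $c\in S$.
\item If $B$ is an action on a vector bundle that is smooth along $W$, and $\sup_{c\in S}\|B_c\|<\infty$, then the same is true of the derivatives of $B_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $a$ with $\|Da|_{TW}\|\leq1/2$. For $c\in S$, let $M_j$ be the supremum of $\|\nabla^{j-1}Dc\|$, computed along the leaves with their Levi-Civita connections. It is finite, and $M_1$ is bounded independently of $c$. Landau's inequality along leafwise geodesics gives $M_j^2\leq CM_{j-1}M_{j+1}$, and so
\begin{equation}\label{eq:interpolation}
M_j\leq C_r(1+M_r)^{(j-1)/(r-1)},\qquad 1\leq j\leq r.
\end{equation}
Take $r\geq2$ so large that $2^{-r}\|D(-a)\|\leq1/2$. Differentiating $c=(-a)\circ c\circ a$ a total of $r$ times gives
\begin{equation*}
M_r\leq\tfrac12M_r+C_r\sum M_{j_1}\cdots M_{j_m},
\end{equation*}
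where the sum is over $j_1+\dots+j_m\leq r$ with $1\leq j_i<r$. In each term $\sum_i(j_i-1)\leq r-2$. By \eqref{eq:interpolation}, $M_r\leq C_r'(1+M_r)^{(r-2)/(r-1)}$, which bounds $M_r$ independently of $c$. This proves (1).

For (2), fix a metric and a compatible connection on the bundle, both smooth along $W$. Let $N_j$ be the supremum of $\|\nabla^jB_c\|$. We have $B_c(x)=B_{-a}((c+a)x)\,B_c(ax)\,B_a(x)$. If $2^{-r}\|B_a\|\|B_{-a}\|\leq1/2$, this identity and (1) give $N_r\leq\frac12N_r+C_r\sum_{j<r}N_j$. Since $N_j\leq C_r(1+N_r)^{j/r}$, we conclude as before.
\end{proof}

\section{Limits of a wall}\label{sec:wall}

In this section and the next two, $\alpha$ has bounded walls. Fix a wall $H=\ker\chi$ and an element $b\in H$ that lies on no other wall. Write $E^s,E^u,W^s,W^u$ for the bundles and foliations of $b$, which may be trivial, and set
\begin{equation*}
E^c=T\cO\oplus E^\chi\oplus E^{-\chi}.
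\end{equation*}
Then $TM=E^s\oplus E^c\oplus E^u$, and $Dh|_{E^c}$ is bounded uniformly in $h\in H$.

\subsection{Center leaves}

The integrability statement below is a case of the coherence of diffeomorphisms with Lyapunov stable center; see \cite{HPS,HHU}. We include the argument.

\begin{lemma}\label{lem:center}
The bundles $E^c\oplus E^s$, $E^c\oplus E^u$ and $E^c$ are tangent to continuous invariant foliations $W^{cs}$, $W^{cu}$ and $W^c$ with uniformly $C^\infty$ leaves. Each is subfoliated by those of $\cO,W^{\pm\chi},W^s,W^u$ that are tangent to it. The derivatives of each order of $h$ along $W^c$ are bounded uniformly in $h\in H$.
\end{lemma}

\begin{proof}
Call a path \emph{standard} if it has one leg in each of $\cO,W^\chi,W^{-\chi},W^s,W^u$, in this order. In a chart, the displacement along a short standard path is the sum of five vectors in complementary subspaces, up to an error that is uniformly $o$ of their size. A degree argument then shows that nearby points $x,y$ are joined by a standard path of length $O(d(x,y))$.

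A \emph{$cs$-path} is a path with finitely many legs in the first four foliations. The forward iterates of $b$ multiply its length by at most a fixed constant. Suppose that $x$ and $y$ are joined by a short $cs$-path. Then the two ends of the $W^u$-leg of the standard path stay close in forward time, so that leg is trivial. Repeating this in small steps gives the same conclusion for every $cs$-path of small diameter.

Let $P$ be the set of endpoints of the $cs$-paths from $x$ that stay in a small ball. We have shown that the chord between $y,y'\in P$ makes an angle with $(E^c\oplus E^s)(y)$ that tends to zero with $d(y,y')$, uniformly. So $P$ lies in a Lipschitz graph over $(E^c\oplus E^s)(x)$. By the degree argument, its projection is open and contains a ball of uniform radius. Thus $P$ is a $C^1$ manifold tangent to $E^c\oplus E^s$. These manifolds are the plaques of $W^{cs}$.

The foliation $W^{cs}$ is subfoliated by the common stable foliation tangent to $E^\chi\oplus E^s$ and by the weak foliation of $W^{-\chi}$. Hence its leaves are uniformly $C^\infty$. We construct $W^{cu}$ in the same way, and $W^c$ by intersection. The last assertion follows from Lemma \ref{lem:higher} for $W^{\pm\chi}$ and Journ\'e's lemma in the center leaves.
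\end{proof}

Let $L_x$ be the universal cover of $W^c(x)$, based at $x$. The action of $A$ and the splitting of $E^c$ lift to $L_x$. If $l\in L_x$ lies over $z$, then moving the base point to $l$ identifies $L_x$ with $L_z$.

An \emph{arrow} from $x$ to $y$ is a homeomorphism $g\colon L_x\to L_y$ that preserves base points. It carries center paths starting at $x$ to center paths starting at $y$. We say that arrows $g_n$ from $x_n$ converge to $g$ if $x_n\to x$, and $g_n(\gamma_n)\to g(\gamma)$ uniformly whenever center paths $\gamma_n$ from $x_n$ converge uniformly to $\gamma$. Composition of arrows is continuous.

There are two basic kinds of arrows. First, each $h\in H$ gives an arrow $h_x$ from $x$ to $hx$.

Second, let $y\in W^s(x)$. For large $n$, the $W^s$-holonomy inside $W^{cs}$ is defined from a center ball of fixed radius about $(nb)x$ to the center plaque of $(nb)y$. Pulling back by $nb$, we obtain a holonomy map into $W^c(y)$, defined on a center ball about $x$ whose radius does not depend on $x$ or $y$. It can therefore be continued along every center path. This gives an arrow $\eta_{xy}$ from $x$ to $y$, with inverse $\eta_{yx}$. It depends continuously on $(x,y)$ as long as the distance along $W^s$ stays bounded. The same applies to $W^u$. By composition, every \emph{$su$-path}, that is, every path with finitely many legs in $W^s$ and $W^u$, has a holonomy arrow.

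If $x'$ is near $x$, a unique point of the center plaque of $x$ is joined to $x'$ by a short $W^s$-leg followed by a short $W^u$-leg. We write
\begin{equation}\label{eq:theta}
\theta_{x'}\colon L_x\to L_{x'}
\end{equation}
for the resulting homeomorphism. Under these identifications, convergence of arrows amounts to convergence of their endpoints together with locally uniform convergence of maps. In particular, it is metrizable.

\subsection{The groupoid of limits}

Let $\cH$ be the closure of $\{h_x : h\in H,\ x\in M\}$. By Lemma \ref{lem:center} and the Arzel\`a--Ascoli theorem, $\cH$ is compact. Its elements are $C^\infty$ diffeomorphisms with uniformly bounded derivatives of each order, and convergence in $\cH$ is $C^\infty$ on plaques. They commute with $A$ and preserve the splitting of $E^c$. The set $\cH$ is closed under inverses, under change of base point, and under composition on either side with elements of $H$.

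\begin{proposition}\label{prop:groupoid}
The set $\cH$ contains the holonomy of every $su$-path and is closed under composition. For $x$ in a residual subset of $M$, every arrow of $\cH$ from $x$ is a limit of arrows $h_x$ with $h\in H$.
\end{proposition}

\begin{proof}
Let $\{\mathcal U_m\}$ be a countable base of $\cH$. The set $O_m$ of points $x$ such that $h_x\in\mathcal U_m$ for some $h\in H$ is open. Call $x$ \emph{generic} if it lies on the boundary of no $O_m$ and is recurrent for both $b$ and $-b$. Periodic points are recurrent and dense, so generic points form a residual set.

If $g\in\mathcal U_m$ is an arrow from $x$, then $x\in\overline{O_m}$. For generic $x$ this gives $x\in O_m$, which proves the last assertion. It also shows that
\begin{equation}\label{eq:compose}
g'g\in\cH\quad\text{if } g,g'\in\cH \text{ and } g' \text{ starts at a generic point where } g \text{ ends},
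\end{equation}
because $g'g$ is then a limit of arrows $hg$ with $h\in H$.

Let $x$ be generic and $y\in W^s(x)$. Choose $n_j\to\infty$ with $(n_jb)x\to x$. After passing to a subsequence, $(n_jb)_x\to g_1$ and $(n_jb)_y\to g_2$ in $\cH$, and both limits end at $x$. We have
\begin{equation*}
(n_jb)_y\,\eta_{xy}=\eta_{(n_jb)x,(n_jb)y}\,(n_jb)_x,
\end{equation*}
and the holonomy on the right tends to the identity of $L_x$. Hence $\eta_{xy}=g_2^{-1}g_1$, which lies in $\cH$ by \eqref{eq:compose}. The same holds for $W^u$. Using \eqref{eq:compose} again, $\cH$ contains the holonomy of every $su$-path whose vertices are generic.

The sequences of vertices of $su$-paths with a given pattern of legs form a topological manifold. Each vertex is a continuous open map from this manifold to $M$. So the paths with generic vertices are dense, and $\cH$ contains all holonomies.

Finally, let $g=\lim(h_n)_{x_n}$ end at $y$ and let $g'=\lim(h_n')_{y_n}$ start at $y$. Both $h_nx_n$ and $y_n$ tend to $y$. Let $\eta_n$ be the holonomy of a short $su$-path with two legs from $h_nx_n$ to the center plaque of $y_n$. Then $\eta_n$ tends to the identity of $L_y$. The arrows $h_n'\eta_nh_n$ lie in $\cH$ and converge to $g'g$.
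\end{proof}

Define the \emph{class} $\cC(x)$ to be the set of endpoints of the arrows of $\cH$ from $x$. By Proposition \ref{prop:groupoid}, these are the classes of a closed equivalence relation. They are saturated by $H$, $W^s$ and $W^u$, and $A$ permutes them. Continuous $H$-invariant functions are constant on classes, and the space of classes is compact and Hausdorff. So this space is $Y_H$. Note also that the $H$-orbit of a generic point is dense in its class.

\section{Proof of Theorem \ref{thm:factor}}\label{sec:factor}

Let $G_x$ be the set of diffeomorphisms $g$ of $L_x$ that belong to $\cH$ when $l$ and $g(l)$ are taken as base points. This condition does not depend on $l\in L_x$. By Proposition \ref{prop:groupoid}, $G_x$ is a group. It contains the action of $H$ and commutes with $A$, and its orbits are exactly the preimages in $L_x$ of the classes.

Since $\cH$ is compact, $G_x$ is locally compact and acts properly. A locally compact group acting effectively by $C^\infty$ diffeomorphisms of a connected manifold is a Lie group, and the action is $C^\infty$ \cite[Chapter V]{MZ}. We regard the Lie algebra $\fg_x$ of $G_x$ as a space of vector fields on $L_x$.

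Changes of base point and arrows of $\cH$ conjugate the groups $G_x$ to each other. The maps \eqref{eq:theta} therefore make $\fg=\bigsqcup_x\fg_x$ a continuous vector bundle over $M$. Moving the base point along orbits gives a continuous action of $A$ on $\fg$. Evaluation at the base point is a continuous bundle map
\begin{equation*}
\ev\colon\fg\to E^c,
\end{equation*}
and it is equivariant because $G_x$ commutes with $A$. Its image $V(x)$ is the tangent space to the $G_x$-orbit. Let $\ev^\pm\colon\fg\to E^{\pm\chi}$ be the components of $\ev$, and let $V^\pm$ be their images.

\begin{lemma}\label{lem:rank}
The maps $\ev^\pm$ have constant rank, and $V+T\cO=V^+\oplus V^-\oplus T\cO$ at every point.
\end{lemma}

\begin{proof}
Choose an Anosov element $a$ near $b$ with $\chi(a)>0$. Then $E^s_a=E^{-\chi}\oplus E^s$. The rank of $\ev^+$ is constant along orbits. It is constant along $W^s$ because holonomies lie in $\cH$. We show that it is also constant along $W^{-\chi}$.

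Let $X\in\fg_x$ be tangent to $T\cO\oplus E^{-\chi}$ at some $l\in L_x$. The flow of $X$ preserves both $X$ and the splitting, so the whole flow line through $l$ is tangent to $T\cO\oplus E^{-\chi}$. Short arcs of this line stay short under forward iteration by $a$. By the local product structure in the center leaf, the line lies in the weak $W^{-\chi}$-leaf of $l$. The flow of $X$ permutes the weak leaves, so it preserves this one, and $X$ is tangent to it at each of its points. Thus the kernel of $\ev^+$ is constant along this leaf.

It follows that the rank of $\ev^+$ is constant on the weak stable leaves of $a$. The set where it is smallest is closed, so it is all of $M$ by Lemma \ref{lem:minimal}. The same argument applies to $\ev^-$.

Now $V^\pm$ are continuous invariant subbundles. The transposes of $\ev^\pm$ embed $(V^+)^*$ and $(V^-)^*$ as continuous invariant subbundles of $\fg^*$. The element $a$ uniformly contracts the first and uniformly expands the second, so their intersection is zero at every point. This means that $(\ev^+,\ev^-)\colon\fg\to V^+\oplus V^-$ is onto, which is the second assertion.
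\end{proof}

We identify $T\cO$ with the trivial bundle with fiber $A$, so that $H\subset V(x)$ for every $x$.

\begin{lemma}\label{lem:alternative}
Either $Y_H$ is a point, or $V=H\oplus V^+\oplus V^-$ at every point.
\end{lemma}

\begin{proof}
Let $Z=\{x : T_x\cO\subset V(x)\}$. By Lemma \ref{lem:rank}, the rank of $\ev$ equals $k+\dim V^++\dim V^-$ on $Z$, and it is smaller by one elsewhere. So $Z$ is open. The generators of $A$ are $G_x$-invariant vector fields, so they are tangent to a $G_x$-orbit everywhere if they are tangent to it at one point. Hence $Z$ is the set of points whose class is fixed by $A$, and so it is closed.

If $Z=M$, then $A$ acts trivially on $Y_H$. By uniform continuity, the projection to $Y_H$ is then constant on the stable and unstable leaves of an Anosov element, as well as on orbits. So $Y_H$ is a point.

If $Z$ is empty, then $V/H$ is the graph of a continuous equivariant bundle map $V^+\oplus V^-\to T\cO/H$. The action on the target is isometric, and each of $V^\pm$ is contracted by some element. So the map is zero.
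\end{proof}

Assume from now on that $Y_H$ is not a point. All $G_x$-orbits then have the same dimension, and their components form a $C^\infty$ foliation of $L_x$. Let $K_x$ be the stabilizer of the base point, and let $\Sigma$ be a slice there for the proper action of $G_x$. Two points of $\Sigma$ lie in the same $G_x$-orbit exactly when they lie in the same $K_x$-orbit. Since the orbit dimension is constant, the compact group $K_x$ acts on $\Sigma$ through a finite group.

For $x'$ near $x$, apply $\theta_{x'}^{-1}$ to the base point of $L_{x'}$, and project the result to $\Sigma$ along the local $G_x$-orbit. This defines a continuous open map $F$ from a neighborhood of $x$ in $M$ to $\Sigma$. Two points of the neighborhood are in the same class exactly when their images are in the same $K_x$-orbit.

These orbits are finite, so $F$ is locally constant along $W^s$ and $W^u$. It is smooth along $W^c$, because the elements of $\cH$ have uniformly bounded derivatives. We apply Journ\'e's lemma first to $W^c$ and $W^s$ inside $W^{cs}$, and then to $W^{cs}$ and $W^u$. It follows that $F$ is $C^\infty$. It is a submersion, with
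\begin{equation*}
\ker DF=H\oplus V^+\oplus V^-\oplus E^s\oplus E^u.
\end{equation*}

The quotients $\Sigma/K_x$ are therefore local models for $Y_H$. The changes of chart are induced by elements of $\cH$, so they are $C^\infty$. Thus $Y_H$ is a closed orbifold and $M\to Y_H$ is a $C^\infty$ submersion. The action of $A$ descends to a $C^\infty$ flow with no fixed points, and the tangent bundle of $Y_H$ pulls back to
\begin{equation*}
(T\cO/H)\oplus(E^\chi/V^+)\oplus(E^{-\chi}/V^-).
\end{equation*}

If the last two summands vanish, then $Y_H$ is a circle with a transitive flow. If neither vanishes, the flow is Anosov. If exactly one vanished, some element of the flow would have Jacobian less than $1$ everywhere, which is impossible on a closed orbifold. This proves Theorem \ref{thm:factor}. \qed

\section{Proof of Theorem \ref{thm:algebraic}}\label{sec:algebraic}

In this section every $Y_H$ is a point or a circle. For each wall $H=\ker\chi$, the previous two sections give the following facts. The group $A$ acts transitively on the set of classes. Each class is saturated by $W^{\pm\chi}$. Some $H$-orbit is dense in its class.

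\subsection{The derivative cocycle}

\begin{proposition}\label{prop:derivative}
For each $\chi\in\Delta$ there is a continuous invariant field $J_\chi$ of endomorphisms of $E^\chi$, with positive eigenvalues and constant conjugacy class, such that the following holds. Let $J(a)$ equal $\chi(a)J_\chi$ on each $E^\chi$ and $0$ on $T\cO$. Then the cocycle
\begin{equation*}
U_a=e^{-J(a)}Da
\end{equation*}
preserves a continuous Riemannian metric $q$ on $M$.
\end{proposition}

\begin{proof}
Fix $\chi$ and $x$, and let $\cH$ be the groupoid of $H=\ker\chi$. For $a\in A$ and an arrow $g\in\cH$ from $ax$ to $y$, we have a linear map
\begin{equation*}
Dg\circ Da\colon E^\chi(x)\to E^\chi(y),
\end{equation*}
which we say has \emph{degree} $\chi(a)$. Since $\cH$ is compact and contains $H$, the maps of bounded degree and their inverses are uniformly bounded. The maps with $y=x$ form a group $\mathcal N$, on which the degree is additive.

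Choose $a_0$ acting trivially on $Y_H$ with $\tau=\chi(a_0)>0$, and let $P\in\mathcal N$ have degree $\tau$. The real Jordan decomposition gives $P=P_ee^{\tau J}$, where $P_e$ generates a bounded group, $J$ has real spectrum, and $P_e$ commutes with $J$. The eigenvalues of $J$ are positive because $a_0$ expands $E^\chi$.

For $Q\in\mathcal N$, the maps $P^nQP^{-n}$ all have the same degree. So they are bounded, and hence so is $e^{n\tau J}Qe^{-n\tau J}$ for $n\in\Z$. Since $\operatorname{ad}J$ has real spectrum, $J$ commutes with $Q$.

Consequently the maps $Qe^{-(\deg Q)J}$, for $Q\in\mathcal N$, form a group. It is bounded, as one sees by writing $Q=Q'P^n$ with $0\leq\deg Q'<\tau$. Choose an inner product on $E^\chi(x)$ that this group preserves.

Transport $J$ and the inner product to $E^\chi(y)$ by $Dg\circ Da\circ e^{-\chi(a)J}$. The result does not depend on $a$ and $g$. Every $y\in M$ is reached with $a\in[0,1]a_0$, so compactness of $\cH$ shows that the transported structures are continuous. By construction, the field $J_\chi$ so obtained is invariant, and $e^{-\chi(a)J_\chi}Da$ is isometric on $E^\chi$. Let $q$ be the orthogonal sum of these metrics and a constant metric on $T\cO$.
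\end{proof}

For an eigenvalue $r$ of $J_\chi$, put $\lambda=r\chi$ and let $E^{[\lambda]}$ be the generalized eigenbundle. Put also $E^{[0]}=T\cO$. Then $TM=\bigoplus_\lamb\!$ is replaced by the finer continuous invariant splitting $TM=\bigoplus_\lambda E^{[\lambda]}$. On $E^{[\lambda]}$, the map $Da$ scales lengths by $e^{\lambda(a)}$ up to a polynomial factor.

\subsection{Smoothness of invariant structures}

Fix $\beta\in\Delta$. Until the last paragraph of this subsection, \emph{smooth} means smooth along $W^\beta$.

A smooth vector bundle with an action $B$ is \emph{pure of weight} $\mu\in A^*$ if $e^{-\mu(a)}B_a$ is bounded uniformly in $a\in A$. It is \emph{admissible} if it has a filtration by smooth invariant subbundles with pure quotients. Duals, tensor products and extensions of admissible bundles are admissible.

\begin{lemma}\label{lem:section}
Let $\cA$ be a smooth affine bundle with an action, modelled on an admissible vector bundle $\cV$. Every continuous invariant section $s$ of $\cA$ is smooth.
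\end{lemma}

\begin{proof}
Let $\cV'$ be the largest proper term of the filtration. If the image of $s$ in $\cA/\cV'$ is smooth, then $s$ lies in a smooth invariant affine subbundle modelled on $\cV'$. By induction we may therefore assume that $\cV$ is pure, of weight $\mu$.

Suppose first that $\mu\notin\R\beta$, and choose $a$ with $\beta(a)<0<\mu(a)$. Write $s=s_0+w$, where $s_0$ is any smooth section. Invariance of $s$ gives $B_aw(x)=w(ax)+e(x)$ with $e$ smooth. Hence
\begin{equation*}
w(x)=\sum_{n\geq0}B_{(n+1)a}(x)^{-1}e((na)x).
\end{equation*}
The element $a$ contracts the leaves of $W^\beta$. So the $n$-th term and each of its leafwise derivatives are $O(e^{-n\mu(a)})$, and $w$ is smooth.

Now suppose that $\mu\in\R\beta$, and let $H=\ker\beta$. The action of $H$ on $\cV$ is bounded. Realize $\cA$ as a bundle of affine hyperplanes in a vector bundle with a linear action. This vector bundle is spanned by $\cV$ and the invariant section $s$, so the action of $H$ on it is bounded too. By Lemma \ref{lem:higher}, the elements of $H$ act on the leaves of $W^\beta$, and on $\cA$ over these leaves, with uniformly bounded derivatives of each order.

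Choose $x$ whose $H$-orbit is dense in $\cC(x)$. For $y\in\cC(x)$, take $h_n\in H$ with $h_nx\to y$ and pass to a limit. We obtain a $C^\infty$ isomorphism between the restrictions of $\cA$ to neighborhoods of $x$ in $W^\beta(x)$ and of $y$ in $W^\beta(y)$. It covers a map sending $x$ to $y$, and it preserves $s$. The sizes of the neighborhoods are bounded below, and the derivatives of the isomorphism and its inverse are bounded above, independently of $y$.

Since $W^\beta(x)\subset\cC(x)$, the graph of $s$ over $W^\beta(x)$ is $C^\infty$ \emph{homogeneous}: its germs at any two points are related by a local diffeomorphism of the ambient manifold. A locally compact $C^r$ homogeneous subset of a manifold is a $C^r$ submanifold. This is due to Repov\v s, Skopenkov and \v S\v cepin \cite{RSS} for $r=1$, and to Wilkinson \cite[Theorem B]{Wilkinson} for integers $r\geq2$. So the graph is a $C^\infty$ submanifold.

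Its projection to $W^\beta(x)$ is bijective, and has constant rank by homogeneity. It is therefore a diffeomorphism, and $s$ is $C^\infty$ on $W^\beta(x)$. The isomorphisms above transfer the bounds on the derivatives of $s$ near $x$ to every point of $\cC(x)$. The translates of $\cC(x)$ by a compact subset of $A$ cover $M$, so $s$ is smooth.
\end{proof}

\begin{proposition}\label{prop:smooth}
The fields $J(a)$ and the metric $q$ are $C^\infty$ on $M$.
\end{proposition}

\begin{proof}
Let $\beta(a)<0$ and $t\in\R$. The bundle $\bigoplus_{\lambda(a)\leq t}E^{[\lambda]}$ is the more contracted term of a dominated splitting for $a$. It is the attracting fixed section of the graph transform of a large multiple of $-a$, and this element expands the leaves of $W^\beta$. By the $C^r$ section theorem \cite[Section 3]{HPS}, applied on the disjoint union of these leaves, the bundle is smooth.

We have $\lambda'\leq\lambda$ on the half space $\{\beta<0\}$ exactly when $\lambda'-\lambda\in\R_{\geq0}\beta$. Taking finite intersections, we see that
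\begin{equation*}
E^{\geq\lambda}=\bigoplus_{t\geq0}E^{[\lambda+t\beta]}
\end{equation*}
is smooth. The corresponding sum $E^{>\lambda}$ over $t>0$ is either zero or of the same form, so it is smooth too. The quotient $Q^\lambda=E^{\geq\lambda}/E^{>\lambda}$ is a smooth bundle with an action $B$, and it is continuously isomorphic to $E^{[\lambda]}$.

We claim that $Q^\lambda$ is admissible. This is clear for $\lambda=0$. For $\lambda=r\chi$, the kernels of the powers of $J_\chi-r$ form a continuous invariant filtration with pure quotients, and we must check that it is smooth. Fix an Anosov element $a$ with $\beta(a)<0$. The kernel of $(J_\chi-r)^m$ consists of the vectors $v$ with
\begin{equation}\label{eq:growth}
\|B_{na}v\|=O(n^{m-1}e^{n\lambda(a)})\quad\text{as }n\to\infty.
\end{equation}
For nearby points $x,y$ of a leaf, let $I_{x,y}\colon Q^\lambda(x)\to Q^\lambda(y)$ be parallel transport along the leafwise geodesic, for some smooth leafwise connection. Consider
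\begin{equation*}
\Pi_{x,y}=\lim_{n\to\infty}B_{na}(y)^{-1}\,I_{(na)x,(na)y}\,B_{na}(x).
\end{equation*}
Consecutive terms differ by $B_{na}(y)^{-1}\epsilon_n(y)B_{na}(x)$, where $\epsilon_n$ and its derivatives in $y$ are exponentially small. The two outer factors and their derivatives contribute, together, only a polynomial in $n$. So the limit exists, is $C^\infty$ in $y$, and is close to $I_{x,y}$ for $y$ near $x$. It is equivariant under $a$, so it preserves condition \eqref{eq:growth}. This proves the claim.

By extension, $E^{>\lambda}$ is admissible. The complements to $E^{>\lambda}$ in $E^{\geq\lambda}$ form a smooth affine bundle modelled on $\operatorname{Hom}(Q^\lambda,E^{>\lambda})$, and $E^{[\lambda]}$ is a continuous invariant section of it. By Lemma \ref{lem:section}, $E^{[\lambda]}$ is smooth. Hence $TM$ is admissible.

Lemma \ref{lem:section} now applies to the invariant section $J(a)$ of $\operatorname{End}(TM)$. So $J(a)$ is smooth, and $U$ is a smooth action on $TM$, pure of weight zero. One more application of the lemma, with the action induced by $U$, shows that $q$ is smooth.

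We have shown that $J(a)$ and $q$ are smooth along every $W^\beta$. They are smooth along $\cO$ by their invariance under $Da$ and $U_a$ respectively. By Journ\'e's lemma they are $C^\infty$.
\end{proof}

\subsection{The homogeneous structure}

We construct a connection $\nabla$ on $TM$ such that
\begin{equation}\label{eq:connection}
U_a(\nabla_XY)=\nabla_{Da(X)}(U_aY)\quad\text{for all }a\in A.
\end{equation}
Along orbits, we define it by taking $U$ as its parallel transport.

The partial connections on $TM$ along $E^\chi$ are the sections of an affine bundle modelled on $(E^\chi)^*\otimes\operatorname{End}(TM)$. Let $A$ act on this bundle through $Da$ in the direction of differentiation and through $U_a$ on the field being differentiated. An element with $\chi(a)$ large acts as a contraction on the space of continuous sections. Its unique fixed section is invariant under all of $A$, by commutativity. This section is $C^\infty$ by Lemma \ref{lem:section} and Journ\'e's lemma. Adding these partial connections gives a $C^\infty$ connection that satisfies \eqref{eq:connection}.

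\begin{lemma}\label{lem:parallel}
The metric $q$, the fields $J(a)$, the generators of $A$, and the torsion and curvature of $\nabla$ are all parallel.
\end{lemma}

\begin{proof}
Let $S$ be a $C^\infty$ tensor field that is invariant under $U$. It is parallel along orbits by definition. For $X\in E^\chi$, \eqref{eq:connection} gives $\|\nabla_XS\|=\|\nabla_{Da(X)}S\|$, and the right side tends to zero as $\chi(a)\to-\infty$. So $S$ is parallel. This applies to $q$, to $J(a)$ and to the generators.

Since $J(a)$ is parallel and $Da=e^{J(a)}U_a$, equation \eqref{eq:connection} shows that $\alpha$ preserves $\nabla$. Let $S$ be the torsion or the curvature. Then $S$ is $\alpha$-invariant, so $e^{-J(a)}S(y)=U_aS((-a)y)$ is bounded in $a$ for each $y$. The map $J(a)$ acts on tensors with real spectrum, so $e^{-J(a)}$ fixes $S(y)$. Hence $S$ is invariant under $U$, and it is parallel.
\end{proof}

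Lift everything to the universal cover $\widetilde M$. The connection is complete, because it preserves a metric lifted from a closed manifold. On a simply connected manifold with a complete connection whose torsion and curvature are parallel, every linear isomorphism between tangent spaces that preserves these two tensors extends uniquely to an affine transformation \cite[Chapter VI, Section 7]{KN}.

Let $G$ be the group of affine isometries of $\widetilde M$ that preserve the fields $J(a)$ and the generators of $A$. It is a closed subgroup of the isometry group of $q$, and it commutes with $\alpha$ and with $U$. By Lemma \ref{lem:parallel}, parallel transport along any path extends to an element of $G$. So $G$ is transitive, and $\widetilde M=G/K$, where $K$ is the compact stabilizer of a point $o$. The deck group $\Gamma$ is a cocompact lattice in $G$, and $M=\Gamma\backslash G/K$.

For $a\in A$, let $\rho(a)\in G$ be the element that extends the parallel transport $U_a\colon T_o\widetilde M\to T_{ao}\widetilde M$. Elements of $G$ commute with $U$ and are determined by their derivatives at $o$. It follows that $\rho$ is a homomorphism and that its image centralizes $K$. Finally, for $g\in G$,
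\begin{equation*}
a(go)=g(ao)=g\rho(a)o.
\end{equation*}
So $\alpha$ is algebraic. This proves Theorem \ref{thm:algebraic}, and together with Theorem \ref{thm:factor} it proves Theorem \ref{thm:main}. \qed

\section{Applications to periodic data and $\Z^k$ actions}\label{sec:applications}

\subsection{A closing lemma}

We no longer assume that the walls are bounded. Fix an Anosov element $a$, and write $W^s_r(x)$ and $W^u_r(x)$ for the balls of radius $r$ in its stable and unstable leaves. For $\kappa>0$, call $c\in A$ \emph{$\kappa$-hyperbolic} if
\begin{equation}\label{eq:kappa}
\|Dc|_{E^s_a}\|\leq\kappa\quad\text{and}\quad\|D(-c)|_{E^u_a}\|\leq\kappa
\end{equation}
at every point. Such elements may have directions arbitrarily close to a wall, so we need a closing lemma that is uniform over them.

\begin{lemma}\label{lem:closing}
There are $\kappa,C,\delta_0>0$ with the following property. Let $c,e$ be $\kappa$-hyperbolic, and suppose that $d(cx,w)<\delta$ and $d(ew,x)<\delta$, where $\delta<\delta_0$. Then there are $y\in W^u_{C\delta}(x)$ with $cy\in W^u_{C\delta}(cx)$, a periodic point $p\in W^s_{C\delta}(y)$, and $e'\in A$ with $|e'|\leq C\delta$, such that $(c+e+e')p=p$.
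\end{lemma}

\begin{proof}
By uniform transversality there is a constant $C_1$ such that, if $d(z,z')<\delta$ and $r$ is small, weak stable holonomy maps $W^u_r(z)$ into $W^u_{C_1(r+\delta)}(z')$. Starting from $W^u_\delta(x)$, apply in turn the holonomy to $W^u(ew)$, the map $-e$, the holonomy to $W^u(cx)$, and the map $-c$. If $\kappa$ is small in terms of $C_1$, the result is a continuous map of the closed disk to itself. Let $y$ be a fixed point. Then $cy\in W^u_{C\delta}(cx)$.

The maps $c$ and $e$ commute with $A$ and contract stable leaves. So there is $e'=O(\delta)$ such that $(c+e+e')y$ lies on the stable leaf of $y$, at distance $O(\delta)$ from $y$. The element $c+e+e'$ contracts this leaf by a factor of at most $1/2$, so it has a fixed point $p\in W^s_{C\delta}(y)$. This element is Anosov. Its fixed set is compact, invariant, and locally a single orbit, so $p$ is periodic.
\end{proof}

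\subsection{Proof of Theorem \ref{thm:periodic}}

\subsubsection*{$(1)\implies(2)$}
Fix $a$ with $\chi(a)=-1$, and write $c=h+ta$ with $h\in\ker\chi$ and $t=-\chi(c)$. Then $\|Dc|_{E^\chi}\|\leq C\|D(ta)|_{E^\chi}\|$, which tends to zero as $t\to\infty$.

\subsubsection*{$(2)\implies(1)$}
Fix $\chi\in\Delta$ and $b\in\ker\chi$. It is enough to bound $D(tb)|_{E^\chi}$ for $t\geq0$, since we may then let $b$ run over a basis of $\ker\chi$ and its negative. Choose an Anosov element $a$ with $\chi(a)<0$, so close to $b$ that $\beta(a)\beta(b)\geq0$ for all $\beta\in\Delta$. Let $m(t)$ be the least $m\geq0$ for which $tb+ma$ is $\kappa$-hyperbolic, with $\kappa$ as in Lemma \ref{lem:closing}. If $m(t)$ is bounded, we are done.

Suppose instead that $m(t_n)\to\infty$, and put $c_n=t_nb+m(t_n)a$. Then $\beta(c_n)\to-\infty$ for every $\beta$ with $\beta(a)<0$. By minimality of $m(t_n)$, one of the inequalities in \eqref{eq:kappa} is an equality at some point. After passing to a subsequence, and replacing $a,b$ by $-a,-b$ if necessary, we have points $x_n$ with
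\begin{equation*}
\|Dc_n|_{E^s_a(x_n)}\|=\kappa,\qquad x_n\to x,\qquad c_nx_n\to z.
\end{equation*}

Fix a small $\delta>0$. By Lemma \ref{lem:minimal} and compactness, there is $R$ such that every ball of radius $R$ in a weak unstable leaf is $\delta/2$-dense. Apply this to the ball about $(sa)z$, for a large $s$. We obtain $w\in W^u_{\delta/2}(z)$ and $e\in A$, with $e-sa$ bounded in terms of $R$, such that $d(ew,x)\leq\delta/2$. For $s$ large enough, $e$ is $\kappa$-hyperbolic. Lemma \ref{lem:closing} now applies to $c_n,e,x_n,w$ for all large $n$, and gives $y_n$, $p_n$ and $e_n'$.

We claim that, if $\delta$ is small enough, then
\begin{equation}\label{eq:lower}
\|Dc_n|_{E^s_a(p_n)}\|\geq\kappa/2\quad\text{for all large }n.
\end{equation}
Fix a small $r$ independent of $\delta$. Consider the weak unstable holonomies from $W^s_r(x_n)$ to $W^s(y_n)$ and from $W^s_r(c_nx_n)$ to $W^s(c_ny_n)$. They move points by a distance that tends to zero with $\delta$, uniformly in $n$. The map $c_n$ intertwines them. Indeed, this holds near $x_n$, and it persists by continuity because the images of both stable disks remain small.

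Hence the restrictions of $c_n$ to the local stable leaves of $x_n$ and $y_n$ are uniformly $C^0$ close. By Lemma \ref{lem:higher} their second derivatives are bounded independently of $n$, so they are uniformly $C^1$ close. The same bound compares the derivatives at $y_n$ and $p_n$. This proves \eqref{eq:lower}.

The elements $e+e_n'$ are bounded. So $\|D(c_n+e+e_n')|_{E^s_a(p_n)}\|$ is bounded away from zero. On the other hand, $c_n+e+e_n'$ fixes the periodic point $p_n$, and $\beta(c_n+e+e_n')\to-\infty$ whenever $E^\beta\subset E^s_a$. This contradicts (2). \qed

\subsection{Proof of Corollary \ref{cor:conformal}}

Let $p$ be periodic. The logarithms of the moduli of the joint eigenvalues of its stabilizer on $E^\chi(p)$ extend to linear functionals on $A$. They are negative on the half space $\{\chi<0\}$, so they are positive multiples of $\chi$. Since $E^\chi$ is contracted uniformly, these multiples are bounded below by some $r_0>0$ that does not depend on $p$. Thus, if $cp=p$ and $\chi(c)<0$, the spectral radius of $Dc|_{E^\chi(p)}$ is at most $e^{r_0\chi(c)}$.

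In both cases of the corollary, the norm of $Dc|_{E^\chi(p)}$ is at most a fixed multiple of its spectral radius. By Theorem \ref{thm:periodic} the walls are bounded, and Theorem \ref{thm:main} applies.

In the case of line bundles, pass to a connected finite cover on which they are all oriented. The arrows of $\cH$ preserve the oriented lines and the generators of $A$. So each compact stabilizer $K_x$ of Section \ref{sec:factor} acts on $E^c(x)$ by positive diagonal matrices, and hence trivially. It therefore acts trivially on the slice, and every $Y_H$ is a manifold. \qed

\subsection{Proof of Corollary \ref{cor:Zk}}

Let $M=(N\times\R^k)/\Z^k$ be the suspension. We view $N$ as a fiber of $M\to\mathbb T^k$. These fibers are tangent to $\bigoplus_\chi E^\chi$.

Suppose that every $Y_H$ is a point or a circle. By Proposition \ref{prop:smooth} and Lemma \ref{lem:parallel}, the bundles $E^\chi$ are $C^\infty$ and parallel, so $\nabla$ restricts to an invariant connection on $N$. An Anosov element of $\Z^k$ has dense periodic points, so it is transitive. Benoist and Labourie \cite{BL} proved that a transitive Anosov diffeomorphism with $C^\infty$ stable and unstable bundles and an invariant $C^\infty$ connection is $C^\infty$ conjugate to an affine map of an infranilmanifold. The other elements of the action commute with this hyperbolic affine map, so they are affine as well \cite{Walters}.

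Otherwise, for some wall $H=\ker\chi$ there is a submersion $\pi\colon M\to Y_H$ with $\pi(ax)=\psi^{\chi(a)}\pi(x)$, where $\psi$ is Anosov. Let $\omega$ be the $1$-form on $Y_H$ that vanishes on the stable and unstable bundles and equals $1$ on the generator of $\psi$. Then $\pi^*\omega$ is the pullback of the constant form $\chi$ on $\mathbb T^k$. So $\omega$ is $C^\infty$ and closed.

The map $\pi$ sends $N$ submersively into a leaf $Y_0$ of $\ker\omega$. Its image is open and compact in the leaf, so $\pi(N)=Y_0$, and $Y_0$ is a closed orbifold transverse to $\psi$. The times $t$ with $\psi^tY_0=Y_0$ form a discrete subgroup $t_0\Z$ of $\R$, which contains $\chi(\Z^k)$. Hence $\Z^k$ acts on $Y_0$ by powers of the Anosov diffeomorphism $\psi^{t_0}$. \qed

\begin{thebibliography}{DSVX}

\bibitem[AS]{AS} W. Ambrose and I. M. Singer, \emph{On homogeneous Riemannian manifolds}, Duke Math. J. \textbf{25} (1958), 647--669.

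\bibitem[BL]{BL} Y. Benoist and F. Labourie, \emph{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables}, Invent. Math. \textbf{111} (1993), 285--308.

\bibitem[DSVX]{DSVX} D. Damjanovi\'c, R. Spatzier, K. Vinhage and D. Xu, \emph{The Zimmer program for partially hyperbolic actions}, arXiv:2211.08195.

\bibitem[DX]{DX} D. Damjanovi\'c and D. Xu, \emph{On classification of higher rank Anosov actions on compact manifold}, Israel J. Math. \textbf{238} (2020), 745--806.

\bibitem[DZ]{DZ} D. Damjanovi\'c and J. Zhang, \emph{On the stability of rank-one factors for Anosov $\Z^k$-actions}, arXiv:2610.33228.

\bibitem[HHU]{HHU} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{A survey of partially hyperbolic dynamics}, Fields Inst. Commun. \textbf{51} (2007), 35--87.

\bibitem[HPS]{HPS} M. W. Hirsch, C. C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

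\bibitem[J]{Journe} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana \textbf{4} (1988), 187--193.

\bibitem[KaSa1]{KaSa06} B. Kalinin and V. Sadovskaya, \emph{Global rigidity for totally nonsymplectic Anosov $\Z^k$ actions}, Geom. Topol. \textbf{10} (2006), 929--954.

\bibitem[KaSa2]{KaSa07} B. Kalinin and V. Sadovskaya, \emph{On the classification of resonance-free Anosov $\Z^k$ actions}, Michigan Math. J. \textbf{55} (2007), 651--670.

\bibitem[KaSp]{KaSp} B. Kalinin and R. Spatzier, \emph{On the classification of Cartan actions}, Geom. Funct. Anal. \textbf{17} (2007), 468--490.

\bibitem[KN]{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of differential geometry}, Vol. I, Interscience, 1963.

\bibitem[KS]{KS97} A. Katok and R. J. Spatzier, \emph{Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Tr. Mat. Inst. Steklova \textbf{216} (1997), 292--319.

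\bibitem[LM]{LM} H. Lee and A. Maldonado, \emph{On the classification of volume-preserving Anosov actions by higher-rank lattices}, arXiv:2611.36597.

\bibitem[Mo]{Molino} P. Molino, \emph{Riemannian foliations}, Progress in Math. 73, Birkh\"auser, 1988.

\bibitem[MS]{MS} A. Maldonado and M. Son, \emph{Rigidity phenomena for time changes of products of Anosov flows}, arXiv:2606.04521.

\bibitem[MZ]{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem[RHW]{RHW} F. Rodriguez Hertz and Z. Wang, \emph{Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. \textbf{198} (2014), 165--209.

\bibitem[RSS]{RSS} D. Repov\v s, A. B. Skopenkov and E. V. \v S\v cepin, \emph{$C^1$-homogeneous compacta in $\R^n$ are $C^1$-submanifolds of $\R^n$}, Proc. Amer. Math. Soc. \textbf{124} (1996), 1219--1226.

\bibitem[SV]{SV} R. Spatzier and K. Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. \textbf{37} (2024), 731--859.

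\bibitem[V]{Vinhage} K. Vinhage, \emph{Instability for rank one factors of product actions}, J. Mod. Dyn. \textbf{21} (2025), 607--620.

\bibitem[Wa]{Walters} P. Walters, \emph{Conjugacy properties of affine transformations of nilmanifolds}, Math. Systems Theory \textbf{4} (1970), 327--333.

\bibitem[Wi]{Wilkinson} A. Wilkinson, \emph{The cohomological equation for partially hyperbolic diffeomorphisms}, Ast\'erisque \textbf{358} (2013), 75--165.

\end{thebibliography}

\end{document}
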